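# A Nielsen–Thurston trichotomy and the sharp entropy bound for the ray graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be the mapping class group of the plane minus a Cantor set, acting on the ray graph. We classify its elements. A class is elliptic exactly when it is reducible. An irreducible class is loxodromic if its rotation number is rational, and parabolic otherwise. Parabolic classes exist, with every irrational rotation number. We also prove that every homeomorphism in a class of translation length τ has topological entropy at least τ log 3, and that log 3 is optimal. This removes the smoothness hypothesis from a theorem of Bavard, Calegari and Walker, as they conjectured, and improves their constant log 2.

## 1. Introduction

Let $K\subset\mathbb R^2$ be a Cantor set, let $S=S^2\setminus(K\cup\{\infty\})$, and let $\Gamma$ be the orientation-preserving mapping class group of $S$. The vertices of Calegari's *ray graph* $\mathcal R$ [C2] are the isotopy classes of simple arcs in $S$ from $\infty$ to $K$. Two classes are adjacent if they have representatives with disjoint interiors. Bavard [B] proved that $\mathcal R$ is hyperbolic and unbounded. Put
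$$\tau(g)=\lim_{n\to\infty} d(\alpha,g^n\alpha)/n .$$
A class $g$ is *elliptic* if its orbits are bounded, *loxodromic* if $\tau(g)>0$, and *parabolic* otherwise. The group $\Gamma$ also acts on the circle of geodesic rays issuing from $\infty$ [C1, BW2], so $g$ has a rotation number $\operatorname{rot}(g)\in\mathbb R/\mathbb Z$.

For surfaces of finite type, Nielsen–Thurston theory tells us which classes are loxodromic on the curve graph, and shows that these classes force positive entropy. We prove the corresponding statements for $\Gamma$.

### Previous results

Bavard and Walker described the boundary of $\mathcal R$ [BW1]. They showed that loxodromic classes have rational rotation number and Morse–Smale dynamics on the circle [BW2]. Families of loxodromic classes were constructed in [B, MV, AMP]. Bestvina, Fanoni and Tao [BFT] classified big mapping classes under tameness hypotheses. Fanoni and Hensel [FH] found a parabolic big mapping class for the nonseparating curve graph, which requires positive genus. To my knowledge, neither a parabolic class for $\mathcal R$ nor a characterization of the three types was known.

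Bavard, Calegari and Walker [BCW] proved that $h_{\rm top}(f)\ge\tau(g)\log 2$ for every $C^\infty$ diffeomorphism $f$ of $S^2$ representing $g$, using Yomdin's theorem. They conjectured that smoothness is unnecessary.

### New results

Give $S$ a complete hyperbolic metric of the first kind. A *ray* is a complete geodesic issuing from the cusp $\infty$, and a *loop* is a simple ray that returns to $\infty$. Two rays are *disjoint* if they do not cross; they may coincide.

Call $g$ **reducible** if some simple ray $\ell$ is disjoint from a loop and from all its own images $g^n\ell$.

**Theorem A.** *Let $g\in\Gamma$.*

1. *$g$ is elliptic if and only if it is reducible.*
2. *$g$ is loxodromic if and only if it is irreducible and $\operatorname{rot}(g)$ is rational.*
3. *$g$ is parabolic if and only if it is irreducible and $\operatorname{rot}(g)$ is irrational.*

**Theorem B.** *For every irrational $\theta$, there is a parabolic $g\in\Gamma$ with $\operatorname{rot}(g)=\theta$.*

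**Theorem C.** *Let $f$ be any homeomorphism representing a loxodromic class $g$. For every $\varepsilon>0$ there is a compact $f$-invariant set $X\subset\mathbb R^2\setminus K$ such that both*
$$h_{\rm top}(f|_X)\qquad\text{and}\qquad\limsup_{n\to\infty}\tfrac1n\log\#\big(\operatorname{Fix}(f^n)\cap X\big)$$
*are at least $\tau(g)\log3-\varepsilon$. Consequently, every homeomorphism $f$ of $S^2$ representing any $g\in\Gamma$ satisfies*
$$h_{\rm top}(f)\ \ge\ \tau(g)\log 3 .$$
*Equality holds for some $C^\infty$ diffeomorphism with $\tau(g)=1$.*

Calegari showed that a class moving some vertex a distance one is a product of two commutators. As in [B, §4.4], this gives $\operatorname{scl}\le2\tau$. Hence stable commutator length also forces entropy: $h_{\rm top}(f)\ge\frac12\operatorname{scl}(g)\log3$.

**Remark.** The paper [BCW] reduces its conjectured inequality to a more general conjecture. This says that $h_{\rm top}(f)$ bounds the exponential growth rate of the number of disjoint subarcs of $f^n(\alpha)$ of diameter at least $\epsilon$, for any arc $\alpha$. That statement is false. The map $z\mapsto2z$ of the sphere has zero entropy, yet an arc ending at $0$ can cross the annulus $2^{-n-1}\le|z|\le2^{-n}$ at least $2^n$ times for every $n$. A topological conjugacy makes the arc smooth.

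We instead construct a horseshoe out of geodesics and show that it persists for every representative. The persistence argument is modelled on Handel's global shadowing [H], an approach also suggested in [BCW].

## 2. Preliminaries

Write $S=\mathbb H/\pi$, where $\mathbb H$ is the upper half-plane. We arrange that its point at infinity $\omega$ lies over the cusp, with stabilizer generated by $T(z)=z+1$. The points of $\pi\omega$ are the *cusp points*. They are dense in $\partial\mathbb H$.

Every lift $R$ of a homeomorphism of $S$ extends to a homeomorphism of the closed disc $\overline{\mathbb H}$, and the boundary values are unchanged by isotopy [CC]. If $Y$ is a geodesic or a region bounded by geodesics, $R_\#Y$ denotes the geodesic or region obtained by applying $R$ to the ideal endpoints.

The letter $F$ always denotes a lift fixing $\omega$. It acts on $\mathbb R$ as an increasing homeomorphism commuting with $T$. For $\gamma\in\pi$ we write
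$$\gamma_n=F^n\gamma F^{-n}\in\pi.$$

For $x\in\mathbb R$, let $[x]$ be the vertical geodesic from $\omega$ to $x$, and let $\ell_x$ be its projection. This identifies the set of rays with $\mathbb R/\mathbb Z$. The rays $\ell_x,\ell_y$ cross if and only if $[x]$ crosses some $\gamma[y]$, which is an open condition. A *short ray* is a simple ray converging to a point of $K$; these are the vertices of $\mathcal R$. A *fan* is a nonempty closed set of pairwise disjoint simple rays.

Let $\widehat{\mathcal R}$ be the graph of all simple rays, with edges given by disjointness. The simple rays form a compact set and disjointness is a closed relation. Therefore **balls of $\widehat{\mathcal R}$ are closed in $\mathbb R/\mathbb Z$**.

**Theorem (Bavard–Walker [BW1]).** *All loops and short rays lie in one component of $\widehat{\mathcal R}$, the main component. The inclusion of $\mathcal R$ into it is a quasi-isometry. Every other component is a clique, and these cliques correspond bijectively and equivariantly to the points of $\partial\mathcal R$.*

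These cliques, and the rays in them, are called *high-filling*. A high-filling clique is a ball, hence a fan. We also use the fact that a parabolic isometry of a hyperbolic space fixes exactly one boundary point, and a loxodromic isometry exactly two [DSU, §6.1].

A *cusp arc* is a ray $a=\ell_{\gamma\omega}$ with $\gamma\notin\langle T\rangle$. It need not be simple. Let $c(a)=c(\gamma)$ be the absolute value of the lower left entry of $\gamma\in\mathrm{PSL}_2\mathbb R$. This is Penner's lambda length [P]. It has three standard properties.

* Only finitely many cusp arcs have $c(a)$ below a given bound.
* If an ideal quadrilateral with cusp vertices has diagonals $a,b$ and opposite sides $a',b'$, then $c(a)c(b)>c(a')c(b')$, by the Ptolemy relation.
* By direct computation,
$$|\gamma y-\gamma\omega|\cdot|y-\gamma^{-1}\omega|=c(\gamma)^{-2}.\tag{1}$$

In particular, if $g$ has no periodic cusp arc and $F$ lifts $g$, then $c(\gamma_n)\to\infty$ as $n\to\pm\infty$ for each $\gamma\notin\langle T\rangle$.

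## 3. Elliptic classes are reducible

**Lemma 3.1.** *If $g$ has a periodic cusp arc, then it preserves a finite fan of loops.*

*Proof.* Suppose $g^q$ fixes a cusp arc, and let $F$ be the lift of $g^q$ with fixed points in $\mathbb R$. On the cusp arcs fixed by $g^q$, the function $\bar c(a)=\prod_{j=0}^{q-1}c(g^ja)$ is $g$-invariant and attains its minimum on a finite set. We claim that this set is a fan.

Suppose two minimizers $a=\ell_x$ and $b=\ell_y$, possibly equal, cross. Say $[x]$ crosses $\gamma[y]$. Two cusp arcs cross finitely often, so the $\gamma_n$ take finitely many values. Thus $\gamma\omega$ and $\gamma y$ are periodic, hence fixed, under the increasing map $F$. The sides of the quadrilateral with diagonals $[x],\gamma[y]$ therefore project to cusp arcs fixed by $g^q$. For opposite sides $a',b'$, the Ptolemy inequality gives $\bar c(a)\bar c(b)>\bar c(a')\bar c(b')$. This contradicts minimality. ∎

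**Lemma 3.2.** *Suppose $g$ has no periodic cusp arc, a lift $F$ fixes $x$ and $y$, the ray $\ell_y$ is simple, and $[x]$ crosses $\gamma[y]$. Let $J\ni x$ and $J'\ni y$ be the intervals under $\gamma[y]$ and $\gamma^{-1}[x]$. After possibly replacing $F$ by $F^{-1}$, the intervals $F^nJ$ shrink to $x$ and the intervals $F^{-n}J'$ shrink to $y$ as $n\to+\infty$. In particular, one of $x,y$ is attracting and the other is repelling.*

*Proof.* The geodesics $\gamma[y]$ and $\gamma_1[y]$ both cross $[x]$ and do not cross each other. So we may assume $FJ\subset J$.

As $n\to-\infty$, the endpoint $\gamma_n\omega$ of $F^nJ$ stays away from $x$. Applying (1) to $\gamma_n^{-1}$ and $x$ gives $|F^nJ'|\to0$.

It follows that the endpoint $\gamma_n^{-1}\omega$ of $F^nJ'$ moves away from $y$ as $n$ increases. Applying (1) to $\gamma_n$ and $y$ gives $|F^nJ|\to0$ as $n\to+\infty$. ∎

**Lemma 3.3.** *If $\operatorname{rot}(g)$ is irrational, then the unique minimal set $\mathcal M\subset\mathbb R/\mathbb Z$ of $g$ is a fan.*

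*Proof.* Lift $\mathcal M$ and the invariant probability measure to $\mathbb R$. The measure has no atoms and has support $\mathcal M$. Suppose $[x]$ crosses $\gamma[y]$ with $x,y\in\mathcal M$. Since crossing is open, we may assume that $y$ is accumulated by $\mathcal M$ from both sides.

The interval between $\gamma\omega$ and $\gamma y$ has positive measure, and so does the interval between $y$ and $\gamma^{-1}\omega$. Their images under $F^n$ have the same measures, so their lengths are bounded below. By (1), $c(\gamma_n)$ is bounded. This is impossible, since $g$ has no periodic ray. ∎

**Lemma 3.4.** *Let $\ell_z$ be a simple ray crossing every loop. Then any two cusp points are separated by a lift of $\ell_z$. The set $C(z)$ of all rays disjoint from $\ell_z$ is a fan.*

*Proof.* A geodesic that crosses a side of an ideal quadrilateral also crosses a diagonal.

Suppose some cusp arc is disjoint from $\ell_z$, and choose one with $c$ minimal. It is not a loop, so two of its lifts cross. The sides of their quadrilateral are also disjoint from $\ell_z$, and the Ptolemy inequality contradicts minimality. This proves the first claim.

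If $[x]$ crosses $\gamma[y]$, then a lift of $\ell_z$ separating $\omega$ from $\gamma\omega$ crosses $[x]$ or $\gamma[y]$. This proves the second. ∎

**Proposition 3.5.** *A class is elliptic if and only if it is reducible.*

*Proof.* A reducible class has an orbit of diameter at most one in the main component, so it is elliptic.

Let $g$ be elliptic. We first find an invariant fan in the main component. By Lemma 3.1 we may assume that $g$ has no periodic cusp arc. Balls are closed, so the orbit closure of a short ray lies in the main component. It contains a minimal set $\mathcal M$.

If $\operatorname{rot}(g)$ is irrational, then $\mathcal M$ is a fan by Lemma 3.3. Otherwise $\mathcal M$ is a periodic orbit, of period $q$ say. The germs of $g^q$ at its points are conjugate, so by Lemma 3.2 no two of its rays cross. Again $\mathcal M$ is a fan.

If a ray of $\mathcal M$ is disjoint from a loop, we are done. Otherwise, Lemma 3.4 shows that the fan $C(z)$ is the same for all $z\in\mathcal M$, so it is invariant. If all its rays crossed every loop, the same lemma would make it a component of $\widehat{\mathcal R}$ containing no loop. So one of its rays is disjoint from a loop, and $g$ is reducible. ∎

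## 4. Rational rotation number

Let $C$ be a high-filling clique and $\widetilde C\subset\mathbb R$ its preimage. By Lemma 3.4, $C=C(z)$ for every $z\in\widetilde C$. The set $\widetilde C$ contains no cusp point, so it is nowhere dense. A *gap* is a component $G$ of $\mathbb R\setminus\widetilde C$, and its *side* $e_G$ is the geodesic joining its endpoints.

Fix $z\in\widetilde C$. The set $\mathbb R\setminus\widetilde C$ is the union of the open intervals under the non-vertical lifts of $\ell_z$. These intervals are nested or disjoint. None is a whole gap, since each has a cusp endpoint. Hence **for every $z\in\widetilde C$ and every gap $G$, lifts of $\ell_z$ converge to $e_G$ from below.**

For $b\in G$, let $Y(G,b)$ be the union of $e_G$ and the part of $[b]$ above it. This set misses all lifts of $\ell_z$. By Lemma 3.4, for $\eta\in\pi$,
$$\eta Y(G,b)\cap Y(G',b')\ne\emptyset\quad\Longrightarrow\quad\eta\in\langle T\rangle.\tag{2}$$
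In particular $e_G$ has trivial stabilizer. So does $z$: otherwise $\ell_z$ would spiral onto a closed geodesic, and $e_G$ would be a lift of that geodesic.

**Proposition 4.1.** *Suppose $\operatorname{rot}(g)$ is rational, $g$ has no periodic cusp arc, and $g$ preserves a high-filling clique $C$. Then $g$ is loxodromic and $C$ is finite. For some power of $g$, the points of $C$ are all attracting fixed points or all repelling fixed points.*

*Proof.* Pass to a power of $g$ and a lift $F$ with fixed points in $\mathbb R$.

**Step 1: $F$ fixes every gap.** This step uses planarity. Suppose $FG\ne G$. Replacing $g$ by its inverse if necessary, assume that $FG$ lies to the right of $G$. Pick $b\in G$ and put $z^\pm=\lim_{n\to\pm\infty}F^nb$. These are fixed points in $\widetilde C$, we have $F(t)>t$ between them, and
$$z^-<b<Fb<z^+\le z^-+1.$$
In particular, $G$ and $FG$ are not translates under $\langle T\rangle$.

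Let $z\in\{z^-,z^+\}$, and let $L=\gamma[z]$ be close to $e_G$. Put
$$p=L\cap[b],\qquad p'=F_\#L\cap[Fb],\qquad h=\operatorname{Im}\gamma^{-1}p,\qquad h'=\operatorname{Im}\gamma_1^{-1}p'.$$
The heights $h,h'$ locate these two crossings along $[z]$. A smaller height means a later crossing.

As $L\to e_G$, the points $p,p'$ converge in $\mathbb H$ and the crossing angles have nonzero limits. By discreteness, $h,h'\to0$. Hence the endpoints of $\gamma^{-1}[b]$ lie on opposite sides of $z$, at distances comparable to $h$. Their images under $F$ are the endpoints of $\gamma_1^{-1}[Fb]$, at distances comparable to $h'$. Since $z^+$ attracts from the left, $h'=O(h)$ for $z=z^+$. Since $z^-$ repels to the right, $h=O(h')$ for $z=z^-$.

Moreover, $|\log(h/h')|=d_{\mathbb H}(\gamma_1\gamma^{-1}p,p')$ tends to infinity. Otherwise $\gamma_1\gamma^{-1}$ would equal a fixed $\eta$ along a subsequence. Then $\eta e_G=e_{FG}$, contrary to (2). So, for $L$ close enough to $e_G$,
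$$h'<h\ \text{ if }z=z^+,\qquad h'>h\ \text{ if }z=z^-.\tag{3}$$

Choose a lift $L_0$ of $\ell_{z^+}$ very close to $e_G$. Let $\sigma$ be the projection of the part of $[b]$ from $\omega$ to $L_0$. Let $\sigma'$ be the projection of the part of $[Fb]$ from $\omega$ to $F_\#L_0$. By (2), these arcs are embedded and disjoint if $L_0$ is close enough to $e_G$.

The map $F_\#$ matches the crossings of $\ell_z$ with $\sigma$ bijectively with its crossings with $\sigma'$. By (3), the ray $\ell_{z^+}$ first meets $\sigma\cup\sigma'$ in $\sigma$, whereas $\ell_{z^-}$ first meets it in $\sigma'$. In particular, these two rays are distinct.

Close up $\ell_{z^+}$ along $\sigma$, and $\ell_{z^-}$ along $\sigma'$, at these first intersections. We obtain two Jordan curves in $S^2$ that meet only at $\infty$. They cross there, because $z^-<b<Fb<z^+<z^-+1$. This contradicts the Jordan curve theorem.

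**Step 2: the dynamics near $C$.** By Step 1, $F$ fixes $\widetilde C$ pointwise. Fix $z\in\widetilde C$ and a gap $G$. Let $J$ be the interval under a lift $\gamma[z]$ close to $e_G$. Then $J$ and $FJ$ intersect, so they are nested. They share no endpoint, because $g$ fixes no cusp arc and $z$ has trivial stabilizer. So $J$ contains a fixed point of $F$.

By Lemma 3.2, $z$ is attracting or repelling. Thus $C$ is discrete, hence finite. The endpoints of $J$ both move inward or both move outward, so the two endpoints of $G$ have the same type. Hence all points of $C$ have the same type, say attracting.

**Step 3: $g$ is loxodromic.** Fix a loop $\alpha$. Choose a closed neighbourhood $V\not\ni\alpha$ of $C$ with $gV\subset V$ and $\bigcap_{n\ge0} g^nV=C$. By compactness, there is $n$ such that every simple ray disjoint from a simple ray of $g^nV$ lies in $V$.

The set $V$ contains a loop $\beta$. Indeed, follow $\ell_z$ until it first meets an arc $\sigma$ as in Step 1, and return along $\sigma$. The resulting loop $\ell_{\gamma^{-1}\omega}$ tends to $\ell_z$ as $L_0\to e_G$.

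By induction, the ball of radius $k$ about $g^{nk}\beta$ in $\widehat{\mathcal R}$ lies in $V$, and so misses $\alpha$. Hence $\tau(g)>0$. ∎

*Proof of Theorem A.* Part (1) is Proposition 3.5. An irreducible $g$ is not elliptic, so it preserves a high-filling clique. It has no periodic cusp arc, by Lemma 3.1.

If $\operatorname{rot}(g)$ is rational, then $g$ is loxodromic by Proposition 4.1. If $\operatorname{rot}(g)$ is irrational, every invariant clique contains the unique minimal set. So $g$ fixes only one point of $\partial\mathcal R$ and is parabolic. ∎

## 5. Entropy

### 5.1 Dividing by three

The following lemma sharpens the "divide by 2" lemma of [BCW]. It uses surgery at a first intersection, as in [HPW].

**Lemma 5.1.** *Let $a,b$ be loops crossing $i$ times. Let $\alpha_0,\beta_0$ be short rays disjoint from $a,b$ respectively. Then $d(\alpha_0,\beta_0)\le\log_3(2i+1)+4$.*

*Proof.* We work with transverse topological arcs and use the following observation. Let $\Delta$ be a disc with $\infty\in\partial\Delta$ and with points of $K$ in its interior. If $b$ cuts $\Delta$ in finitely many chords, of which $k$ do not end at $\infty$, then some short ray in $\Delta$ crosses $b$ at most $k$ times.

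Suppose a short ray $\alpha$ crosses $b$ exactly $j\ge1$ times, minimally in its isotopy class. Let $q$ be the first crossing along $b$. Let $m$ be the number of crossings before $q$ along $\alpha$. There are two ways to get a short ray disjoint from $\alpha$.

* Follow $b$ to $q$, then follow $\alpha$ to its end. After a small push, this ray crosses $b$ at most $j-m-1$ times.
* The initial arcs of $\alpha$ and $b$ up to $q$ bound a disc $\Delta$ that misses the rest of $\alpha$. By minimality, $\Delta$ contains points of $K$. At most $m/2$ chords of $b$ in $\Delta$ avoid $\infty$. So some short ray in $\Delta$ crosses $b$ at most $m/2$ times.

We have $\min(j-m-1,\,m/2)\le(j-1)/3$. Thus one step in $\mathcal R$ divides $2j+1$ by at least three.

By the observation, some short ray disjoint from $a$ has $j\le i$. In at most $\log_3(2i+1)$ steps we reach a short ray disjoint from $b$. Finally, two short rays disjoint from the same loop are at distance at most two. ∎

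### 5.2 A geodesic horseshoe

Let $f$ represent a loxodromic class $g$. It suffices to prove the lower bounds of Theorem C for a power of $f$.

Rays from the two invariant cliques of $g$ cross. By Proposition 4.1 and Lemma 3.2, we may therefore assume that one clique $C^+$ consists of attracting fixed points and the other, $C^-$, of repelling fixed points. Let $F$ be the lift of $f$ fixing their preimages.

Choose consecutive points $y<x$ of $\widetilde C^-\cup\widetilde C^+$ with $y\in\widetilde C^-$ and $x\in\widetilde C^+$. Then $x-y<1$. Put $u=\ell_x$ and $s=\ell_y$, and call their lifts *$u$-lines* and *$s$-lines*.

The crossings of $u$ with $s$ correspond to the elements $\gamma$ such that $\gamma[y]$ crosses $[x]$. The class $g$ acts on crossings by $\gamma\mapsto\gamma_1$, preserving their order along $u$ and their order along $s$. By Lemma 3.2, for each crossing $p$, the points $g^np$ move monotonically to the far end of $u$ as $n\to+\infty$. Likewise the points $g^{-n}p$ move to the far end of $s$. Write $u_p,s_p$ for the initial arcs of $u,s$ ending at $p$.

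The gap of $\widetilde C^+$ containing $y$ ends at $x$, and the gap of $\widetilde C^-$ containing $x$ starts at $y$. Approximating their sides, we find a $u$-line $u^*$ with endpoints $a,a'$ and an $s$-line $s^*$ with endpoints $b,b'$ such that
$$a<y<b<a'<x<b'.\tag{4}$$

A *slab* is a closed region of $\mathbb H$ between two geodesics at positive distance. A slab $W_1\subset W_2$ is a *subslab* if the two complementary half-planes of $W_2$ lie on opposite sides of $W_1$.

Let $W$ be the slab between $[y]$ and $s^*$, and let $W'$ be the slab between $[x]$ and $u^*$. Then $Q=W\cap W'$ is a convex quadrilateral with two $u$-sides, two $s$-sides, and one ideal vertex $\omega$.

**Proposition 5.2.** *There is $c_0>0$ such that, for all large $N$, the map $f^N$ has lifts $R_1,\dots,R_M$ with $M\ge c_0\,3^{N\tau(g)}$ and the following properties:*

* *the $(R_i^{-1})_\#W$ are pairwise disjoint subslabs of $W$;*
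* *the $(R_i)_\#W'$ are pairwise disjoint subslabs of $W'$.*

*Proof.* Put $Q_N=F^N_\#Q$.

**The Markov property.** Choose crossings $p,p'$ so that the $u$-sides of $Q$ project into $u_p$ and its $s$-sides project into $s_{p'}$. The $s$-sides of $Q_N$ project into $s_{g^Np'}$. Since $u_p\cap s_{p'}$ is finite, $u_p\cap s_{g^Np'}$ is empty for large $N$.

A lift of $u_p$ then neither crosses a $u$-side of $Q_N$ nor meets an $s$-side. If it met the interior of $Q_N$, it would lie entirely in that interior. It would then be a vertical $u$-line segment strictly between $[y]$ and $[x]$, which is impossible. The same reasoning applies to $s_{g^Np'}$ and $Q$. So, for every $\gamma\in\pi$,
$$\text{the $u$-sides of $\gamma Q$ miss $\operatorname{int}Q_N$, and the $s$-sides of $Q_N$ miss $\operatorname{int}\gamma Q$.}\tag{5}$$

Let $\mathcal G_N$ be the set of $\gamma$ such that the side of $Q_N$ on $[x]$ crosses the side of $\gamma Q$ on $\gamma[y]$ at a point interior to both sides.

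For $\gamma\in\mathcal G_N$, the line $[x]$ crosses $\gamma Q$ from one $s$-side to the other. By (5), this whole segment belongs to the side of $Q_N$. Since $s$-lines do not cross, $\gamma W$ is a subslab of $F^N_\#W$. Symmetrically, $F^N_\#W'$ is a subslab of $\gamma W'$. Thus, for $R=\gamma^{-1}F^N$, the regions $R^{-1}_\#W$ and $R_\#W'$ are subslabs of $W$ and $W'$.

**Disjointness.** Let $\kappa$ be the number of $\eta\in\pi$ with $\eta Q\cap Q\ne\emptyset$. It is finite, because $Q$ is the union of a compact set and a vertical half-strip in the cusp.

Let $R,R'$ be two of our lifts, and suppose $R_\#W'$ meets $R'_\#W'$. Then some boundary $u$-line of one lies in both. Its crossing with $[y]$ lies in $R_\#Q\cap R'_\#Q$. Whether the crossing of a $u$-line and an $s$-line lies in such a quadrilateral depends only on the order of ideal endpoints. So $Q$ meets $R^{-1}R'Q$, where $R^{-1}R'\in\pi$.

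Likewise, if $R^{-1}_\#W$ meets $R'^{-1}_\#W$, then $Q$ meets $RR'^{-1}Q$. We can therefore select $M\ge\#\mathcal G_N/2\kappa$ lifts with both disjointness properties.

**Counting.** Let $p_1,p_2$ be the projections of the corners $[x]\cap s^*$ and $[y]\cap u^*$. Put $n_N=\#(u_{g^Np_1}\cap s_{p_2})$. Then $\#\mathcal G_N\ge n_N-2$.

Let $p_0$ be the first point of $u$ on $s_{p_2}$. The path $u_{p_0}\cup s_{p_0}$ represents a loop $a_0$, and $u_{g^np_0}\cup s_{g^np_0}$ represents $g^na_0$. Fix $k$ with $p_0\in u_{g^kp_1}$. For $N\ge k$, the paths representing $a_0$ and $g^{N-k}a_0$ both lie in $u_{g^Np_1}\cup s_{p_2}$. After a small push they cross at most $n_N+O(1)$ times.

Let $\alpha$ be a short ray disjoint from $a_0$. Lemma 5.1 gives
$$(N-k)\tau(g)\le d(\alpha,g^{N-k}\alpha)\le\log_3(n_N+1)+O(1).$$
This proves the bound on $M$. ∎

### 5.3 The horseshoe persists

Proposition 5.2 concerns only the boundary values of the $R_i$. We now find actual orbits that stay in a compact set.

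Fix $N$ with $M\ge6$. Call an index *inner* if its subslab is neither first nor last in either of the two families. Let $\Sigma$ be the full two-sided shift on the inner indices, of which there are at least $M-4$. Write $w\mapsto w^+$ for the shift, and define
$$\Phi:\Sigma\times\overline{\mathbb H}\to\Sigma\times\overline{\mathbb H},\qquad\Phi(w,z)=(w^+,R_{w_0}z).$$

**Rows.** A *row* is a sequence of disjoint $\pi$-translates of $W$, each separating its predecessor from its successor.

For a lift $R$ of $f^N$ and $\eta\in\pi$, the slab $R_\#(\eta W)$ contains the $M$ translates $(R\eta R_i^{-1})W$ as disjoint subslabs. Call them the *children* of $\eta W$ under $R$. The children of the members of a row form a row. If $i$ is inner, then $W$ is a child of itself under $R_i$, and is neither the first nor the last child.

Given $w\in\Sigma$, start with $W$ and take children successively under $R_{w_{-n}},\dots,R_{w_{-1}}$. The resulting rows increase with $n$. Their union is a bi-infinite row $(W_j(w))_{j\in\mathbb Z}$ with $W_0(w)=W$. We index it so that positive indices lie beyond $s^*$. Each $W_j(w)$ depends on finitely many letters of $w$. The row of $w^+$ consists of the children of the row of $w$ under $R_{w_0}$.

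Let $P_j^+(w)\subset\overline{\mathbb H}$ be the closed half-disc on the positive side of $W_j(w)$. Let $P_j^-(w)$ be the closed half-disc on the negative side of $W_{-j}(w)$. Let $e=e(w_0)=\pm1$ record whether $R_{w_0}$ preserves or reverses the direction of the row. Counting children gives
$$(R_{w_0})_\#P_j^\pm(w)\subset P^{\pm e}_{Mj+1}(w^+)\qquad(j\ge0).\tag{6}$$

**Lemma 5.3.** *There is a constant $B$ such that, for all $w$ and all $j\ge1$,*
$$R_{w_0}\big(P_j^\pm(w)\big)\subset\operatorname{int}P^{\pm e}_{Mj-B}(w^+).$$
*Interiors are taken in $\overline{\mathbb H}$.*

*Proof.* We treat the sign $+$. Write $W_j(w)=\eta W$ and $P_j^+(w)=\eta P$. Here $P$ is one of the two closed half-discs complementary to $W$; let $P^*$ be the other. Write $R_{w_0}\eta=\eta'R_1$ with $\eta'\in\pi$.

The compact set $R_1(P)$ misses the arc $R_1(P^*\cap\partial\mathbb H)$. A half-disc that lies in $(R_1)_\#P^*$ and is far from $(R_1)_\#W$ lies in a small neighbourhood of that arc. So it misses $R_1(P)$ once its hyperbolic distance from $(R_1)_\#W$ exceeds some $D$. The constant $D$ depends only on $R_1$ and $W$.

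Let $d_0>0$ be the width of $W$, and fix an integer $k>D/d_0$. In the row of $w^+$, walk back $k$ slabs from the children of $W_j(w)$. Translating the previous paragraph by $\eta'$, we see that the half-disc behind the last of these slabs misses $R_{w_0}(P_j^+(w))$. The children of $W_j(w)$ have indices of absolute value at least $M(j-1)+2$. So $B=M+k$ works. ∎

**Escaping points.** Choose $j_0\ge1$ with $Mj-B>j$ for all $j\ge j_0$. Say that a point of $\Sigma\times\overline{\mathbb H}$ *escapes forward* if its $\Phi$-orbit contains a point $(w,z)$ with $z\in\operatorname{int}P^\pm_{j_0}(w)$. By Lemma 5.3, after $k$ more steps the orbit lies in a half-disc of index $j_0+k$. In particular, it leaves every compact subset of $\Sigma\times\mathbb H$.

The set of points escaping forward is open and invariant. Transporting the sign to time zero by the factors $e(w_n)$ splits it into two disjoint open sets $O_+$ and $O_-$.

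Let $A_\pm$ be the two closed arcs of $\partial\mathbb H$ cut off by $W$. On $\partial\mathbb H$, the inclusion (6) holds for the maps themselves. Hence $\Sigma\times A_\pm\subset O_\pm$.

The same construction with $W'$ and the $R_i^{-1}$ gives disjoint open sets $O'_\pm$ of points escaping backward. They contain $\Sigma\times A'_\pm$, where $A'_\pm$ are the closed arcs cut off by $W'$.

Let $Z$ be the set of points that escape in neither direction. It is compact and invariant. By (4), the four arcs cover $\partial\mathbb H$. Therefore
$$Z\subset\Sigma\times E\quad\text{for some compact }E\subset\mathbb H .$$

**The projection $Z\to\Sigma$ is onto.** By (4), we may view $\overline{\mathbb H}$ as a square with one pair of opposite sides in $A_\pm$ and the other pair in $A'_\pm$. Suppose the four open sets cover a fibre $\{w\}\times\overline{\mathbb H}$. Take a subordinate partition of unity $\psi_\pm,\psi'_\pm$. By the Poincaré–Miranda theorem, $\psi_+-\psi_-$ and $\psi'_+-\psi'_-$ have a common zero. Each pair has disjoint supports, so all four functions vanish there. This is absurd.

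**Periodic sequences lift.** Suppose $w$ has period $n$. By surjectivity, the orientation-preserving homeomorphism $R_{w_{n-1}}\cdots R_{w_0}$ of $\mathbb H$ has a relatively compact orbit. By Brouwer's theorem on plane homeomorphisms, it has a fixed point $z\in\mathbb H$. The periodic point $(w,z)$ cannot escape, so it lies in $Z$.

We conclude that $h_{\rm top}(\Phi|_Z)\ge\log(M-4)$, and that $\Phi^n$ has at least $(M-4)^n$ fixed points in $Z$.

**Descent to $S$.** The projection $Z\to S$ semiconjugates $\Phi$ to $f^N$. We claim that its fibres have bounded size. Let $\nu$ bound the number of lifts in $E$ of any point of $S$.

Suppose $(w,z)\in Z$ projects to $q$. The points of $\mathbb H$ on its orbit at times $-n$ and $n$ are lifts in $E$ of $f^{-nN}q$ and $f^{nN}q$. There are at most $\nu^2$ choices for this pair. The pair determines the lift $R_{w_{n-1}}\cdots R_{w_{-n}}$ of $f^{2nN}$. This lift determines the word $w_{-n}\cdots w_{n-1}$, because different words pull $W$ back to disjoint slabs. Then $z$ is determined too. Since $n$ is arbitrary, the fibre has at most $\nu^2$ points.

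Finite-to-one factor maps preserve entropy [Bo, Theorem 17]. Let $X_0\subset S$ be the image of $Z$, and put $X=\bigcup_{j=0}^{N-1}f^jX_0$. Both quantities in Theorem C are at least $\frac1N\log(M-4)$. By Proposition 5.2, this exceeds $\tau(g)\log3-\varepsilon$ for large $N$.

### 5.4 Sharpness

The example is a smooth version of Bavard's tube construction [B]. Let $D$ be the union of a square, a left cap $D_-$ and a right cap $D_+$. Take a diffeomorphism $f$ of $S^2$ that maps $D$ to a thin snake in its interior, as follows. The snake

1. starts with $f(D_-)\subset\operatorname{int}D_-$ and crosses the square through the middle;
2. turns in $D_+$ and returns along the top;
3. turns in $D_-$ around $f(D_-)$, crosses along the bottom, and ends with $f(D_+)\subset\operatorname{int}D_+$.

As in Smale's horseshoe, take $f$ affine and hyperbolic on the three strips, contracting each cap to a sink, and with the complement of $D$ in the basin of a source. The nonwandering set consists of a full 3-shift and three fixed points. So $h_{\rm top}(f)=\log3$.

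Let $\infty$ be the sink in $D_-$. Let $K_0$ be a Cantor set in the open region of $D_+$ enclosed by the first turn and the square. The closure $K$ of the orbit of $K_0$ is a Cantor set. Let $g$ be the class of $f$.

Straighten the disjoint curves $\partial D$, $\partial D_+$ and $f(\partial D_+)$. Let $V$ be the set of short rays that first leave the pair of pants $D\setminus(D_+\cup\{\infty\})$ through $\partial D_+$. It is a nonempty proper subset of the vertices of $\mathcal R$.

Up to homotopy, a ray in $gV$ begins by following the core of the snake into $f(D_+)$. This core forms no bigon with the three curves: its first turn separates $K_0$ from $f(D_+)$, and its second turn separates $\infty$ from $\partial D$. So the geodesic ray begins with the same crossings. In particular, it contains an arc of the pair of pants separating $\infty$ from $\partial D$.

Hence every short ray disjoint from a ray of $gV$ lies in $V$. For $\beta\in V$ and $\alpha\notin V$, we get $d(\alpha,g^k\beta)>k$. So $\tau(g)\ge1$, and the inequality already proved forces $\tau(g)=1$. This completes the proof of Theorem C. ∎

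## 6. Parabolic classes

Fix an irrational $\theta$. In the spirit of the Anosov–Katok method, we build $g$ from partial rotations of larger and larger discs. Each disc is embedded in the next along a system of spirals. Angles are measured in turns, and we put
$$\Lambda_m=\{j+n\theta:\ j,n\in\mathbb Z,\ |n|\le m\}.$$

### 6.1 Models

Let $P(m)$ be the round disc of radius 3 in $\mathbb C$. Its centre will be the puncture $\infty$. For $|n|\le m$, place a tiny round disc $D_n$ centred at $e^{2\pi in\theta}$, containing a Cantor set in its interior. Let $r_n$ be the radial *spoke* from the centre to $D_n$. Let $\delta_n$ be the radial arc from $D_n$ to $\partial P(m)$. We also label these objects by their angles $\lambda\in\Lambda_m$.

The small discs of one model have the same size. In all models they are identified, by rotation and scaling, with one fixed disc carrying a Cantor set and a landing point for the spoke. The disc $P(m)$ is a regular neighbourhood of its *star*, the union of the spokes and the small discs.

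Cut thin radial notches from $\partial P(m)$ to just inside the unit circle, at the angles $m\theta$ and $-(m+1)\theta$, removing $D_m$. Call the result $P^-(m)$. Rotation by $\theta$ is a homeomorphism
$$g_m:P^-(m)\to P^+(m)$$
onto a notched disc that omits $D_{-m}$. It takes $r_n\cup D_n$ to $r_{n+1}\cup D_{n+1}$ for $-m\le n<m$.

### 6.2 Spirals

Given $m\ge1$, let $A$ be the additive monoid generated by the positive elements of $\Lambda_{2m}$. It is a closed discrete subset of $[0,\infty)$ containing $0$ and $1$. Choose
$$L\in(\mathbb Z+\theta\mathbb Z)\setminus A,\qquad L>1.$$
Choose $m'>m$ so that $\Lambda_{m'-1}$ contains $\Lambda_m+(A\cap[0,L])$ and $\Lambda_m+L$.

For each $\lambda\in\Lambda_m$ we draw a spiral $\rho_\lambda$ in $P(m')$. Its radius is a function of the real angle $t\in[\lambda-\epsilon,\lambda+L]$, for a small $\epsilon>0$. We require the following.

* It starts at the centre and ends at the landing point of $D_{\lambda+L}$.
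* It passes outside $D_t$ if $t-\lambda\in A$. It passes inside all other small discs and all notches.
* We have $\rho_{\lambda+1}(t+1)=\rho_\lambda(t)$. If $\lambda<\lambda'$, then $\rho_\lambda>\rho_{\lambda'}$ wherever both are defined.

These requirements are compatible. Suppose $\lambda<\lambda'$ and $\rho_{\lambda'}$ passes outside $D_t$. Then
$$t-\lambda=(t-\lambda')+(\lambda'-\lambda)\in A.$$
So $\rho_\lambda$, if defined at $t$, also passes outside $D_t$. It does not end there, because $L\notin A$. Thus at each small disc we can assign radii in the required order, periodically, and interpolate in between.

We obtain $2m+1$ embedded spirals. They meet only at the centre, where they have the cyclic order of the spokes of $P(m)$. Embed $P(m)$ as a thin neighbourhood of the spirals and their terminal discs. This gives an orientation-preserving embedding
$$\iota:P(m)\to\operatorname{int}\big(P^-(m')\cap P^+(m')\big)$$
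that takes $r_\lambda$ to $\rho_\lambda$ and takes $D_\lambda$ to $D_{\lambda+L}$ by the fixed identification.

Rotating $\rho_\lambda$ by $\theta$ gives a spiral with the same domain, endpoints and inside/outside data as $\rho_{\lambda+\theta}$, whenever both are defined. Linear interpolation of radii is an isotopy between the two systems in $P^+(m')$. By uniqueness of regular neighbourhoods, the embeddings $g_{m'}\iota$ and $\iota g_m$ of $P^-(m)$ are therefore ambient isotopic in the interior of $P^+(m')$. The isotopy fixes the centre and the small discs.

### 6.3 The limit

Iterate this construction to get $m_0<m_1<\cdots$ and discs $P_k=P(m_k)$ with $P_k\subset\operatorname{int}P_{k+1}$. Adjust the partial rotations inductively by the isotopies above, so that each extends the previous one. Their domains and their ranges both exhaust the plane $\bigcup_kP_k$. So they define a homeomorphism of this plane, and hence of its one-point compactification.

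Let $K$ be the union of the added point and all the Cantor sets in the small discs. It is a Cantor set. Call the common centre $\infty$. We obtain a class $g\in\Gamma$.

Let $\xi^k_n$ be the short ray that follows the spoke $r_n$ of $P_k$ and then a fixed arc in the model small disc. For $|n|\le m_k$, these rays are pairwise disjoint and form an orbit segment of $g$. With the appropriate orientation, they are cyclically ordered like the points $n\theta$. Since $m_k\to\infty$, we have
$$\operatorname{rot}(g)=\theta.$$
Moreover, each power $g^n$ moves some short ray a distance at most one. Hence $\tau(g)=0$.

### 6.4 The orbits are unbounded

We adapt Bavard's "begins like" argument [B]. Let $Y_k$ be $P_k$ minus $\infty$ and the interiors of its small discs. Let $\widetilde Y_k\subset\mathbb H$ be the component of its preimage at $\omega$. The lifts of the arcs $\delta_n$ cut $\widetilde Y_k$ into tiles, arranged as a tree. Each tile has one cusp point.

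Let $\Pi$ be the tile of $\omega$. For each $\lambda\in\Lambda_{m_k}$, it has two $\delta$-sides labelled $\lambda$, joined along a lift of $\partial D_\lambda$. Between consecutive labels it borders a lift of $\partial P_k$. Each such lift cuts off a closed *exit interval* of $\mathbb R$.

The complement of the exit intervals is a union of open intervals $I^k_\lambda$, one for each $\lambda\in\Lambda_{m_k}$, in the order of their labels. The interval $I^k_\lambda$ contains the corresponding lift of $\xi^k_\lambda$. The part of $\widetilde Y_k$ beyond a side labelled $\lambda$ accumulates only on $\overline{I^k_\lambda}$, and its cusp points lie in $I^k_\lambda$.

Let $U_k\subset\mathbb R/\mathbb Z$ be the image of $\bigcup_\lambda I^k_\lambda$. Normalize the labels at successive levels so that the lifted spoke $\lambda$ of $P_k$ is the lifted spiral $\rho_\lambda$ of $P_{k+1}$.

**Lemma 6.1.** *We have $I^k_\lambda\subset I^{k+1}_\lambda$. Every ray disjoint from a ray of $U_k$ lies in $U_{k+1}$.*

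*Proof.* Use the tiles of level $k+1$. Let $\lambda=a_1<\dots<a_r$ be the elements of $\lambda+(A\cap[0,L])$. Then $a_r\ge\lambda+1$. The lifted spiral $\rho_\lambda$ passes through tiles $\Pi=\Pi_0,\Pi_1,\dots,\Pi_r$, crossing lifts of $\delta_{a_1},\dots,\delta_{a_r}$.

For $0\le i<r$, choose $\eta_i\in\pi$ taking $\Pi_i$ to $\Pi$, with $\eta_0=1$. Choose it so that the translated spiral leaves $\Pi$ through a side labelled $a_{i+1}$ and, if $i\ge1$, enters through a side labelled $a_i$. For $i\ge1$ we then have
$$\eta_i\omega\in I^{k+1}_{a_i}.$$

Each endpoint of $I^k_\lambda$ is reached by starting at $\omega$, running along one side of $\rho_\lambda$, and continuing along $\partial P_k$ forever. These two paths never backtrack in the tree of tiles. Indeed, $\partial P_k$ always enters and leaves a tile through sides with different labels: this holds along a spiral, around a terminal disc, and between two consecutive spirals.

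So both endpoints of $\eta_iI^k_\lambda$ lie in $\overline{I^{k+1}_{a_{i+1}}}$. The point $\eta_i\omega$ lies neither in this closed interval nor in $\eta_iI^k_\lambda$. Hence
$$\eta_iI^k_\lambda\subset I^{k+1}_{a_{i+1}}.$$
The case $i=0$ is the first claim.

Now let $x\in I^k_\lambda$. For $1\le i<r$, the geodesic $\eta_i[x]$ joins $I^{k+1}_{a_i}$ to $I^{k+1}_{a_{i+1}}$. It crosses $[x']$ for every $x'$ in an exit interval between these two intervals. Since $a_r-a_1\ge1$, this accounts for all exit intervals modulo $\mathbb Z$. So $\ell_x$ crosses every ray outside $U_{k+1}$. ∎

*Proof of Theorem B.* Let $\mathcal M$ be the minimal set of $g$ on the circle, and let $\mu$ be the invariant probability measure, whose support is $\mathcal M$.

For $j\ge k$, let $\lambda'<\lambda<\lambda''$ be consecutive in $\Lambda_{m_j}$. The interval $I^k_\lambda\subset I^j_\lambda$ lies between $\xi^j_{\lambda'}$ and $\xi^j_{\lambda''}$. Poincaré's semiconjugacy to the rotation by $\theta$ gives $\mu(I^k_\lambda)\le\lambda''-\lambda'$, which tends to zero as $j\to\infty$. So each open set $U_k$ has measure zero and misses $\mathcal M$.

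We have $\xi^0_0\in U_0$. By Lemma 6.1, the ball of radius $k$ about $\xi^0_0$ in $\widehat{\mathcal R}$ lies in $U_k$. Every such ball is therefore a closed set disjoint from $\mathcal M$. The orbit of $\xi^0_0$ accumulates on $\mathcal M$, so it lies in no ball. Thus $g$ has unbounded orbits. Since $\tau(g)=0$, it is parabolic. ∎

## References

[AMP] C. Abbott, N. Miller, P. Patel, *Infinite-type loxodromic isometries of the relative arc graph*, Algebr. Geom. Topol. 25 (2025), 563–644.

[B] J. Bavard, *Hyperbolicité du graphe des rayons et quasi-morphismes sur un gros groupe modulaire*, Geom. Topol. 20 (2016), 491–535.

[BCW] J. Bavard, D. Calegari, A. Walker, *Entropy and translation length in the ray graph*, arXiv:2609.17879.

[BW1] J. Bavard, A. Walker, *The Gromov boundary of the ray graph*, Trans. Amer. Math. Soc. 370 (2018), 7647–7678.

[BW2] J. Bavard, A. Walker, *Two simultaneous actions of big mapping class groups*, Trans. Amer. Math. Soc. 376 (2023), 7603–7650.

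[BFT] M. Bestvina, F. Fanoni, J. Tao, *Towards Nielsen–Thurston classification for surfaces of infinite type*, arXiv:2303.12413.

[Bo] R. Bowen, *Entropy for group endomorphisms and homogeneous spaces*, Trans. Amer. Math. Soc. 153 (1971), 401–414.

[C1] D. Calegari, *Circular groups, planar groups, and the Euler class*, Geom. Topol. Monogr. 7 (2004), 431–491.

[C2] D. Calegari, *Big mapping class groups and dynamics*, blog post, Geometry and the Imagination, 2009.

[CC] J. Cantwell, L. Conlon, *Hyperbolic geometry and homotopic homeomorphisms of surfaces*, Geom. Dedicata 177 (2015); arXiv:1305.1379.

[DSU] T. Das, D. Simmons, M. Urbański, *Geometry and Dynamics in Gromov Hyperbolic Metric Spaces*, Amer. Math. Soc., 2017.

[FH] F. Fanoni, S. Hensel, *A big mapping class acting parabolically on the nonseparating curve graph*, arXiv:2409.05647.

[H] M. Handel, *Global shadowing of pseudo-Anosov homeomorphisms*, Ergodic Theory Dynam. Systems 5 (1985), 373–377.

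[HPW] S. Hensel, P. Przytycki, R. Webb, *1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs*, J. Eur. Math. Soc. 17 (2015), 755–762.

[MV] I. Morales, F. Valdez, *Loxodromic elements in big mapping class groups via the Hooper–Thurston–Veech construction*, arXiv:2003.00102.

[P] R. Penner, *The decorated Teichmüller space of punctured surfaces*, Comm. Math. Phys. 113 (1987), 299–339.
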